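\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}

\newcommand{\defn}[1]{\emph{#1}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\bE}{\mathbf{E}}
\DeclareMathOperator{\bias}{bias}
\DeclareMathOperator{\cx}{cx}
\DeclareMathOperator{\Gal}{Gal}

\title{A minor theorem for tensors over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Tensors of a fixed order over a finite field are known to be well-quasi-ordered by restriction. We remove the bound on the order. Call one tensor a minor of another if it is obtained by grouping factors together and applying linear maps. We prove that the class of all tensors over a finite field is well-quasi-ordered by this relation, so that every minor-closed property has finitely many excluded minors. The proof rests on a structure theorem: a tensor that excludes a given minor is a sum of boundedly many polynomials of bounded degree, each written in its own coordinates.
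\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A tensor can be large in two ways: its factors can have large dimension, or there can be many of them. The first kind of largeness is governed by strong finiteness theorems. For tensors of a fixed order, Zariski closed conditions that are preserved by linear maps satisfy the descending chain condition \cite{draisma}, and over a finite field this is true of \emph{all} conditions that are preserved by linear maps \cite{bdr}. Less is known about the second kind. The basic result, due to Draisma and Kuttler \cite{dk}, allows any number of factors, but requires an infinite field and a bound on the ranks of all flattenings into matrices.

This leaves open the finiteness problem over a finite field when nothing at all is bounded. We solve that problem here. Tensors turn out to behave much as graphs do: they are well-quasi-ordered by a natural minor relation, and excluding a single minor forces a rigid structure.

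\subsection{The minor theorem}

Throughout, $k$ is a finite field with $q$ elements. Given finite dimensional vector spaces $V_i$ indexed by a finite set $I$, and a subset $J \subset I$, put $V_J=\bigotimes_{i \in J} V_i$. A \defn{tensor} is a linear form $t$ on $V_I$, and its \defn{order} is $|I|$. In the introduction all tensors have positive order.

A decomposition $I=I_1 \sqcup \cdots \sqcup I_d$ lets us regard $t$ as a $d$-linear form on $V_{I_1} \times \cdots \times V_{I_d}$. We call this a \defn{$d$-flattening} of $t$. A tensor $s$ on $W_1 \otimes \cdots \otimes W_d$ is a \defn{minor} of $t$ if there is such a decomposition, with all parts non-empty, and linear maps $\phi_j \colon W_j \to V_{I_j}$ such that
\begin{displaymath}
s(w_1 \otimes \cdots \otimes w_d)=t(\phi_1(w_1) \otimes \cdots \otimes \phi_d(w_d)).
\end{displaymath}
This relation is reflexive and transitive. Between tensors of the same order it is the usual notion of restriction, up to reordering the factors. It also includes contracting a factor against a vector. Our main result is:

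\begin{theorem}[Minor theorem] \label{thm:minor}
Let $t_1, t_2, \ldots$ be tensors over $k$, of arbitrary orders and dimensions. Then there exist $m<n$ such that $t_m$ is a minor of $t_n$.
\end{theorem}

The usual formal consequences of well-quasi-ordering follow.

\begin{corollary}
Minor-closed classes of tensors over $k$ satisfy the descending chain condition, and each such class $\cX$ is defined by finitely many excluded minors. In particular, there is a constant $c$ such that a tensor belongs to $\cX$ as soon as all of its minors with at most $c$ factors, each of dimension at most $c$, belong to $\cX$.
\end{corollary}

Both the finiteness of $k$ and the grouping of factors are needed. Over an infinite field, tensors of order three already have moduli. If one only allows contractions against vectors and linear maps on the individual factors, then there is an infinite antichain (Example~\ref{ex:cycles}).

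\subsection{The structure theorem}

Choose a line $\lambda_i \subset V_i^*$ for each $i$, and dehomogenize by setting a generator of $\lambda_i$ equal to~$1$. A tensor then becomes a polynomial that is affine-linear in each of $|I|$ groups of variables. We call its total degree the \defn{degree of the tensor at $\lambda$}. A pure tensor has degree~$0$ at a suitable $\lambda$, while a typical tensor has degree close to $|I|$ at every $\lambda$. Our second result says that tensors of small degree account for every proper minor-closed class.

\begin{theorem}[Structure theorem] \label{thm:struc}
For every tensor $s$ over $k$ there is a constant $c$ with the following property. If $t$ is a tensor over $k$ that does not have $s$ as a minor then, over an extension of $k$ of degree at most $c$, we can write $t=t^1+\cdots+t^R$, where $R \le c$ and each $t^a$ has degree at most $c$ at some $\lambda^a$.
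\end{theorem}

On $(k^m)^{\otimes n}$, the tensors of degree at most $c$ at $\lambda$ are spanned by at most $(mn+1)^c$ pure tensors. There are $q^{m^n}$ tensors of this format in all, so the theorem yields a wide gap in growth rates.

\begin{corollary}
Let $\cX$ be a minor-closed class that omits some tensor. There is a polynomial $\pi$ such that $\cX$ contains at most $q^{\pi(mn)}$ tensors on $(k^m)^{\otimes n}$, and each of them has rank at most $\pi(mn)$ over $\overline{k}$.
\end{corollary}

\subsection{Strategy}

If $t$ excludes a minor of order $d$ then its $d$-flattenings have bounded partition rank. They therefore satisfy a multilinear polynomial identity, which can be solved for one of its entries. The resulting formula shows that contracting $t$ against a subspace of bounded codimension lowers $d$ by one. This drives an inductive proof of Theorem~\ref{thm:struc}.

The structure theorem reduces Theorem~\ref{thm:minor} to a statement about polynomials of bounded degree. That statement is not covered by \cite{bdr}, since the only substitutions available are those in which different groups of variables have disjoint supports. We prove it (Theorem~\ref{thm:colored}) by a regularization argument. The same formula as before disposes of the forms of low rank, and the forms of high rank can be adjusted at will.

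\subsection{Relation to previous work}

We draw on several earlier lines of work.
\begin{itemize}
\item The closest result is the restriction theorem of Blatter, Draisma and Rupniewski \cite{bdr}, which gives Theorem~\ref{thm:minor} when the orders are bounded. We recover that case along the way.
\item The operations in our minor relation are those of Snowden's $\Delta$-modules \cite{delta}. Topological noetherianity for tensors of arbitrary order and bounded flattening rank is proved in \cite{dk}, and Lemma~\ref{lem:contract} is a version of a lemma from that paper. See \cite{de,nekrasov} for related results on exterior powers. These papers concern algebraic conditions, and do not apply to arbitrary classes over a finite field.
\item Lemma~\ref{lem:expand} is a form of the elimination step of \cite{draisma} and \cite{bdes}. The device of performing it with a relation of weight $(1,\ldots,1)$ is from \cite[\S 3.1]{stable}, and was used over finite fields in \cite{bdr}.
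\item Corollary~\ref{cor:universal} is an instance of the universality of high rank forms, due to Kazhdan and Ziegler \cite{kz}. Regularization of polynomials over finite fields is developed in \cite{gt}. Lemma~\ref{lem:cut} is close to results of Karam \cite{karam} and Draisma--Karam \cite{dkaram} on subtensors of high rank.
\item Theorem~\ref{thm:struc} is analogous to Laczkovich's theorem \cite{laczkovich} that a function $f$ on a commutative semigroup is a generalized exponential polynomial if $f(x_1+\cdots+x_d)$ is decomposable for some $d$.
\end{itemize}

\subsection{Open questions}

We leave two matters unresolved.
\begin{enumerate}[(a)]
\item Our proof of Theorem~\ref{thm:struc} uses ultraproducts and gives no value for $c$. How does $c$ depend on $s$?
\item Does Theorem~\ref{thm:minor} remain true for multilinear forms over a finite commutative ring?
\end{enumerate}

\subsection{Outline}

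Section~\ref{s:bg} collects the facts we need about multilinear forms. The structure theorem is proved in \S\ref{s:struc}, and the statement about forms of bounded degree in \S\ref{s:colored}. These two sections are independent of each other. We combine them in \S\ref{s:minor} to prove the minor theorem.

\section{Multilinear forms} \label{s:bg}

This section contains three tools: a criterion for solving multi-affine equations, an expansion formula for forms of bounded partition rank, and a lemma on contractions. We write $[n]=\{1,\ldots,n\}$.

\subsection{Rank and bias}

Let $F$ be an $e$-linear form over some field, with $e \ge 2$. Its \defn{partition rank} is the least $r$ such that $F$ is a sum of $r$ forms $G(x_j : j \in B) \cdot H(x_j : j \notin B)$, where $G$ and $H$ are multilinear and $B$ is a non-empty proper subset of $[e]$ that may vary from term to term. Restricting to subspaces does not increase partition rank.

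Fix a non-trivial additive character $\omega$ of $k$. The \defn{bias} of a multilinear form $F$ on finite dimensional $k$-vector spaces is the average $\bias(F)=\bE_x\, \omega(F(x))$. It is a non-negative real number that does not change when $F$ is multiplied by a non-zero scalar. A function on a product of vector spaces is \defn{multi-affine} if it is affine-linear in each argument. It is then uniquely a sum of multilinear \defn{components}, one for each subset of the arguments. We use the following known results.

\begin{theorem} \label{thm:known}
\leavevmode
\begin{enumerate}[(a)]
\item Over any field, and for $e \ge 2$, the form $\sum_{a=1}^R c_a x_{1,a} \cdots x_{e,a}$ with all $c_a \ne 0$ has partition rank $R$.
\item Given $e \ge 2$ and $\epsilon>0$ there is an $r$ such that every $e$-linear form over $k$ of bias at least $\epsilon$ has partition rank at most $r$.
\item If $h$ is a multi-affine function of $e$ arguments over $k$, with $e$-linear component $F$, then $|\bE_x\, \omega(h(x))| \le \bias(F)$. Consequently, restricting a multilinear form to subspaces does not decrease its bias.
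\item If some polynomials on $k^n$ have a common zero, and the sum of their degrees is at most $D$, then they have at least $q^{n-D}$ common zeros.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (a) is from \cite{naslund}. Part (b) is from \cite{bl}; see \cite{janzer,milicevic} for polynomial bounds. Part (c) is \cite[Lemma~2.1 and Claim~3.2]{lovett}. Part (d) is Warning's second theorem \cite{warning}.
\end{proof}

\begin{proposition} \label{prop:solve}
Let $f_1, \ldots, f_a, g_1, \ldots, g_b$ be multi-affine functions of degree at most $e$ on a product of finite dimensional $k$-vector spaces, with $f_i(0)=0$ for all $i$. Suppose that every combination $\sum \alpha_i f_i+\sum \beta_j g_j$ with $\beta \ne 0$ has an $e$-linear component of bias less than $q^{-ea-b}$. Then the $f_i$ and $g_j$ have a common zero.
\end{proposition}

\begin{proof}
The proportion of common zeros is
\begin{displaymath}
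q^{-a-b} \sum_{\alpha,\beta} \bE_x\, \omega\Big( \sum \alpha_i f_i(x)+\sum \beta_j g_j(x) \Big).
\end{displaymath}
The terms with $\beta=0$ contribute $q^{-b}$ times the proportion of common zeros of the $f_i$. This is at least $q^{-ea-b}$ by Theorem~\ref{thm:known}(d). If $\beta \ne 0$, fix the arguments that do not occur in the given component and apply Theorem~\ref{thm:known}(c). We find that the average has absolute value less than $q^{-ea-b}$. The total is therefore positive.
\end{proof}

From now on the parts of a flattening are allowed to be empty; $V_{\emptyset}$ is the ground field.

\begin{corollary} \label{cor:universal}
Let $s$ be a tensor over $k$ of order $d \ge 2$. There is an $r$ such that, if $s$ is not a minor of $t$, then every $d$-flattening of $t$ has partition rank at most $r$.
\end{corollary}

\begin{proof}
A flattening with an empty part has partition rank at most one. Let $F$ be a flattening with non-empty parts $I_1, \ldots, I_d$. Choose bases of the factors $W_j$ of $s$, and take an unknown $y_w \in V_{I_j}$ for each basis vector $w \in W_j$. The $b=\prod \dim W_j$ equations $F(y_{w_1}, \ldots, y_{w_d})=s(w_1, \ldots, w_d)$ have no solution. Every non-trivial combination of them has a non-zero multiple of $F$ as a component, so $\bias(F) \ge q^{-b}$ by Proposition~\ref{prop:solve}. Now apply Theorem~\ref{thm:known}(b).
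\end{proof}

\subsection{Identities}

In this subsection the field is arbitrary, vector spaces may be infinite dimensional, and $e \ge 2$. A \defn{matching} of degree $N$ is a partition of $[e] \times [N]$ into $N$ blocks of the form $\{(1,l_1), \ldots, (e,l_e)\}$. There are $(N!)^{e-1}$ of these. Given a matching $\mu$, an $e$-linear form $F$ on $X_1 \times \cdots \times X_e$, and vectors $y_{j,l} \in X_j$, let $F_{\mu}(y)$ be the product of the values $F(y_{1,l_1}, \ldots, y_{e,l_e})$ over the blocks of $\mu$. An \defn{identity} of degree $N$ is a non-zero formal linear combination $\sum c_{\mu} \mu$ of matchings of degree $N$. The form $F$ \defn{satisfies} it if $\sum c_{\mu} F_{\mu}(y)=0$ for all $y$. Note that this expression is linear in each $y_{j,l}$.

\begin{lemma} \label{lem:identity}
For each $r$, the $e$-linear forms of partition rank at most $r$ satisfy a common identity.
\end{lemma}

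\begin{proof}
List the non-empty proper subsets of $[e]$, each repeated $r$ times, as $B_1, \ldots, B_R$. Each form in question can be written as $\sum_{a=1}^R G_a H_a$, where $G_a$ uses the slots in $B_a$ and $H_a$ uses the others. Treat the values of $G_a$ and $H_a$ on the vectors $y_{j,l}$ as indeterminates. Each $F_{\mu}(y)$ becomes a polynomial in them.

A monomial in one of these polynomials is determined by the following data. First, a labeling of $[e] \times [N]$ by $[R]$, in which each label $a$ is used the same number $n_a$ of times in every slot. Second, for each $a$, a matching of the elements labeled $a$ in the slots of $B_a$, and another in the remaining slots. For a given labeling there are $\prod_a (n_a!)^{e-2} \le (N!)^{e-2}$ choices of these matchings. So at most $R^{eN} (N!)^{e-2}$ monomials occur. For large $N$ this is less than $(N!)^{e-1}$, and the polynomials $F_{\mu}(y)$ are linearly dependent.
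\end{proof}

\begin{lemma} \label{lem:expand}
Let $\cF$ be a non-empty family of $e$-linear forms satisfying a common identity of degree $N$. There exist $M \le N$, a form $F_0 \in \cF$, and vectors $y_{j,l}$ in the $j$th slot of $F_0$, for $j \in [e]$ and $1 \le l<M$, with the following property. Suppose that $F \in \cF$ and vectors $y'_{j,l}$ satisfy
\begin{displaymath}
F(y'_{1,l_1}, \ldots, y'_{e,l_e})=F_0(y_{1,l_1}, \ldots, y_{e,l_e}) \qquad \text{for all $l_1, \ldots, l_e<M$.}
\end{displaymath}
Then for all $x_1, \ldots, x_e$ we have
\begin{equation} \label{eq:expand}
F(x_1, \ldots, x_e)=\sum_{\nu} c_{\nu} \prod_{B \in \rho_{\nu}} F\big( (x_j)_{j \in B},\ (y'_{j,l(\nu,B,j)})_{j \notin B} \big).
\end{equation}
Here the sum has at most $(N!)^{e-1}$ terms, each $\rho_{\nu}$ is a partition of $[e]$ into at least two blocks, and the data $c_{\nu}$, $\rho_{\nu}$, $l(\nu,B,j)$ do not depend on $F$, $y'$, or $x$. Moreover, the $y_{j,l}$ can be taken from prescribed spanning sets.
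\end{lemma}

We call the vectors $y_{j,l}$ \defn{anchors}.

\begin{proof}
Take a common identity of least degree $M$; we have $M \ge 1$. After permuting $[M]$ separately in each slot, we may assume that some matching with non-zero coefficient contains the block $\{(1,M), \ldots, (e,M)\}$. Collect the matchings that contain this block and delete the block from them. This gives a non-zero combination $h$ of matchings of degree $M-1$. By minimality, $h$ takes a non-zero value on some $F_0 \in \cF$ and some vectors $y_{j,l}$. By multilinearity these vectors can be taken from any spanning sets. The combination $h$ takes the same value on $F$ and $y'$.

Now evaluate the identity on $F$ and $y'$, with $y'_{j,M}=x_j$. The matchings containing the distinguished block contribute $F(x_1, \ldots, x_e)$ times the value of $h$. In any other matching the $x_j$ are spread over at least two factors, and the factors with no $x_j$ are constants determined by $F_0$ and $y$. Dividing by the value of $h$ gives \eqref{eq:expand}.
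\end{proof}

\subsection{Contractions}

The next lemma is essentially from \cite[\S 4]{dk}. We give a short proof.

\begin{lemma} \label{lem:contract}
Over an infinite field, let $F \colon V_J \to X$ be a linear map with $\dim X \le m$. There is a subset $S \subset J$ with $|S| \le m$ and a pure tensor $u \in V_{J \setminus S}$ such that $F(V_S \otimes u)=F(V_J)$.
\end{lemma}

\begin{proof}
Let $J=[n]$. By induction, it is enough to show that if $n>m$ then one factor can be contracted without changing the image. For $v \in \prod V_i$ and $0 \le a \le n$, put
\begin{displaymath}
X_a(v)=F(V_1 \otimes \cdots \otimes V_a \otimes v_{a+1} \otimes \cdots \otimes v_n).
\end{displaymath}
These spaces increase with $a$, and their dimensions are constant on a non-empty Zariski open set $O$. As $n>m$, there is an $a \ge 1$ with $X_a=X_{a-1}$ on $O$. Fix $u \in O$. The tensors $v_{a+1} \otimes \cdots \otimes v_n$ with $v=(u_1, \ldots, u_a, v_{a+1}, \ldots, v_n) \in O$ span $V_{a+1} \otimes \cdots \otimes V_n$. Thus $F(V_J)$ is the sum of the spaces $X_a(v)=X_{a-1}(v)$ over these $v$, and each of them lies in $F(V_{J \setminus \{a\}} \otimes u_a)$.
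\end{proof}

\section{The structure theorem} \label{s:struc}

We now prove Theorem~\ref{thm:struc}. In \S\ref{ss:words} we describe sums of tensors of small degree by a vanishing condition. In \S\ref{ss:tame} and \S\ref{ss:induction} we verify this condition for ultraproducts of tensors with bounded flattenings. We return to the field $k$ in \S\ref{ss:descent}. All the spaces $V_i$ in this section are non-zero.

\subsection{Words} \label{ss:words}

Here the field is arbitrary. A \defn{word} $\lambda$ on $I$ is a choice of a line $\lambda_i \subset V_i^*$ for each $i \in I$. A vector in $V_i$ is a \defn{zero} of $\lambda$ if $\lambda_i$ annihilates it. For $J \subset I$, let $E_{\lambda}^D(J) \subset V_J^*$ be the span of the tensors $\bigotimes_{i \in J} \xi_i$ with $\xi_i \in \lambda_i$ for all but at most $D$ indices. This is the space of tensors of degree at most $D$ at $\lambda$. Using bases adapted to $\lambda$, one sees that its annihilator in $V_J$ is spanned by the pure tensors in which at least $D+1$ factors are zeros of $\lambda$. Directly from the definition, we have
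\begin{equation} \label{eq:E}
E_{\lambda}^D(J \sqcup J') \subset E_{\lambda}^D(J) \otimes E_{\lambda}^D(J'), \qquad
V_J^* \otimes E_{\lambda}^D(J') \subset E_{\lambda}^{D+|J|}(J \sqcup J').
\end{equation}
Also, $E^D_{\lambda}(J) \subset E^{D+c}_{\mu}(J)$ if $\lambda$ and $\mu$ differ in at most $c$ places.

Let $\Lambda=(\mu^1, \ldots, \mu^n)$ be a list of words, with repetitions allowed. A pure tensor $\bigotimes_{i \in J} v_i$ is a \defn{$\Lambda$-zero} if there are distinct $i_1, \ldots, i_n \in J$ such that $v_{i_a}$ is a zero of $\mu^a$ for each $a$. We say that $\Lambda$ \defn{kills} a form on $V_J$ if the form vanishes on all $\Lambda$-zeros.

Finally, we say that $J$ \defn{separates} words $\lambda^1, \ldots, \lambda^R$ \defn{to order $N$} if it contains pairwise disjoint sets $J_{ab}$ of size $2N$, for $a<b$, such that $\lambda^a_i \ne \lambda^b_i$ for all $i \in J_{ab}$.

\begin{lemma} \label{lem:sep}
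Suppose that $J \subset I$ separates $\lambda^1, \ldots, \lambda^R$ to order $N$, where $R,N \ge 1$. Let $\Lambda$ be the list in which each $\lambda^a$ appears $N$ times.
\begin{enumerate}[(a)]
\item The sum $\sum_a E_{\lambda^a}^{N-1}(I)$ is direct.
\item Every form on $V_I$ killed by $\Lambda$ belongs to $\sum_a E_{\lambda^a}^{N-1+|J|}(I)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Lambda_a$ be obtained from $\Lambda$ by deleting the $N$ copies of $\lambda^a$, and let $Z_a \subset V_J$ be the span of the $\Lambda_a$-zeros. We claim that $V_J=\sum_a Z_a$. Since two distinct hyperplanes span, $V_J$ is spanned by pure tensors in which each factor indexed by $J_{ab}$ is a zero of $\lambda^a$ or of $\lambda^b$. Given such a tensor, award $J_{ab}$ to an index $c \in \{a,b\}$ such that at least $N$ of these factors are zeros of $\lambda^c$. At most one index is awarded nothing, so the tensor belongs to some $Z_a$. This proves the claim.

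(a) Suppose $\sum_b t^b=0$ with $t^b \in E_{\lambda^b}^{N-1}(I)$. The form $t^b$ vanishes on $Z_a \otimes V_{I \setminus J}$ for $a \ne b$. By the relation it does so for $a=b$ too, and so $t^b=0$.

(b) Let $x \in V_I$ be annihilated by the displayed sum. It suffices to show that $x$ is a linear combination of $\Lambda$-zeros. Write $x=\sum z \otimes x_z$, where $z$ runs over a basis of $V_J$ contained in $\bigcup_a Z_a$. By \eqref{eq:E}, each $x_z$ is annihilated by every $E_{\lambda^a}^{N-1}(I \setminus J)$. Choose $a$ with $z \in Z_a$. Then $x_z$ is a combination of pure tensors with $N$ factors that are zeros of $\lambda^a$, and so $z \otimes x_z$ is a combination of $\Lambda$-zeros.
\end{proof}

\subsection{Tame tensors} \label{ss:tame}

Fix a non-principal ultrafilter on the positive integers, and let $\Omega$ be the ultrapower of $\overline{k}$. It is an algebraically closed field. In \S\ref{ss:tame} and \S\ref{ss:induction}, ``tensor'' means the ultraproduct $t$ of a sequence of tensors $t_n$ over $\overline{k}$. Its index set $I$ is the ultraproduct of the index sets of the $t_n$. All subsets, vectors, forms, and words are \defn{internal}, that is, represented by sequences, and $V_J$ denotes the ultraproduct of the corresponding tensor products. The word ``finite'' keeps its usual meaning, and lists are finite.

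By \L o\'s's theorem, Lemmas~\ref{lem:contract} and~\ref{lem:sep} hold in this setting. We also use countable saturation: if an internal set is covered by an increasing sequence of internal subsets then it equals one of them.

Two words are \defn{equivalent} if they differ in finitely many places. Finitely many pairwise inequivalent words can be separated to any given order by a finite set, and this set can be chosen disjoint from any given finite set. We say that $t$ is \defn{tame} if
\begin{displaymath}
t=t^1+\cdots+t^R, \qquad t^a \in E^D_{\lambda^a}(I),
\end{displaymath}
with $R$ and $D$ finite. Increasing $D$, we can take the $\lambda^a$ to be pairwise inequivalent. Lemma~\ref{lem:sep}(a) then shows that $t^a$ depends only on $t$ and the class of $\lambda^a$. We call it the \defn{part} of $t$ at this class; it depends linearly on $t$. The \defn{spectrum} of $t$ is the finite set of classes at which $t$ has a non-zero part.

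\begin{lemma} \label{lem:tame}
A tensor is tame if and only if it is killed by some list.
\end{lemma}

\begin{proof}
A tensor decomposed as above is killed by the list in which each $\lambda^a$ appears $D+1$ times. Conversely, suppose $(\mu^1, \ldots, \mu^n)$ kills $t$, where we may assume $n \ge 1$. Let $\lambda^1, \ldots, \lambda^R$ represent the classes of these words. Let $C$ be the finite set of places where some $\mu^b$ differs from its representative, and let $\Lambda$ contain each $\lambda^a$ exactly $N=n+|C|$ times. Every $\Lambda$-zero is a $(\mu^1, \ldots, \mu^n)$-zero, so $\Lambda$ kills $t$. Now apply Lemma~\ref{lem:sep}(b) with a finite set $J$.
\end{proof}

For a finite set $S \subset I$ and $x \in V_S$, let $xt$ be the form $y \mapsto t(x \otimes y)$ on $V_{I \setminus S}$. We call $S$ the \defn{support} of $x$, and identify classes of words on $I \setminus S$ with classes of words on $I$. If $t$ is tame then, by \eqref{eq:E}, so is $xt$, and its parts are the $xt^a$. We will use the following observation twice:
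\begin{equation} \label{eq:pin}
\text{if one list kills $xt$ for all pure $x \in V_S$, then $t$ is tame.}
\end{equation}
Indeed, extend the words to $I$ in any way and repeat each of them $|S|+1$ times. The resulting list kills $t$.

For $d \ge 2$, we say that $t$ is \defn{$d$-bounded} if the partition ranks of its $d$-flattenings have a finite upper bound. Each flattening of $xt$ is a restriction of a flattening of $t$, so the same bound holds for $xt$.

\begin{lemma} \label{lem:common}
Let $t$ be $d$-bounded. Let $\cZ$ be an internal set of vectors with finite, possibly varying, supports, and suppose $xt$ is tame for all $x \in \cZ$. Then there is one list that kills $xt$ for all $x \in \cZ$.
\end{lemma}

\begin{proof}
Let $r$ bound the partition ranks. We first show that the spectra of the $xt$ contain at most $r$ classes in total. Suppose that there are $r+1$ distinct classes, with the $a$th lying in the spectrum of $x_at$. Tensoring each $x_a$ with a suitable pure tensor, we can give all the $x_a$ the same finite support $S$ while keeping the $a$th part of $x_at$ non-zero. Since $\Omega$ is infinite, there is a linear combination $x$ of the $x_a$ such that $g=xt$ has all $r+1$ classes in its spectrum.

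Write $g=\sum_{a=1}^R g^a$, where $R>r$, the words $\lambda^a$ are pairwise inequivalent, and $0 \ne g^a \in E^D_{\lambda^a}(I \setminus S)$. Divide $I \setminus S$ into sets $I_1, \ldots, I_d$, each of which separates these words to order $D+1$. Then $g^a$ lies in $\bigotimes_j E^D_{\lambda^a}(I_j)$. Choose $v_{j,a} \in V_{I_j}$ with $g^a(v_{1,a}, \ldots, v_{d,a}) \ne 0$. By Lemma~\ref{lem:sep}(a), we can arrange that $v_{j,a}$ is annihilated by $E^D_{\lambda^b}(I_j)$ for all $b \ne a$. On these vectors the flattening of $g$ is diagonal with $R$ non-zero entries. This contradicts Theorem~\ref{thm:known}(a).

Now choose words representing all the classes that occur, and let $\Lambda_N$ be the list containing each of them $N$ times. Every $xt$ is killed by some $\Lambda_N$. By saturation, a single $N$ works for all $x \in \cZ$.
\end{proof}

\subsection{The main induction} \label{ss:induction}

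The heart of the structure theorem is the following statement.

\begin{proposition} \label{prop:tame}
For every $d \ge 2$, every $d$-bounded tensor is tame.
\end{proposition}

We treat $d=2$ first. In both proofs we will have a subset $I' \subset I$ with finite complement and a pure tensor $u=\bigotimes_{i \in I'} u_i$. For $J \subset I'$ we then put $u_J=\bigotimes_{i \in J} u_i$, and for $x \in V_J$ we put $\hat{x}=x \otimes u_{I' \setminus J} \in V_{I'}$.

\begin{lemma} \label{lem:two}
Every $2$-bounded tensor is tame.
\end{lemma}

\begin{proof}
Let $t \ne 0$ be $2$-bounded, and let $r$ be the largest rank of a $2$-flattening. Choose a flattening of this rank and vectors on which its matrix is the $r \times r$ identity. Apply Lemma~\ref{lem:contract} to each side in turn. We obtain disjoint finite sets $S_1$ and $S_2$, vectors $y_a \in V_{S_1}$ and $z_b \in V_{S_2}$, and a pure tensor $u$ on $I'=I \setminus (S_1 \cup S_2)$, such that $t(y_a \otimes z_b \otimes u)=\delta_{ab}$.

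For any decomposition $I'=J_1 \sqcup J_2$, the flattening along $(S_1 \cup J_1, S_2 \cup J_2)$ has rank at most $r$, and its matrix on the vectors $y_a \otimes u_{J_1}$ and $z_b \otimes u_{J_2}$ is the identity. Hence, for $\alpha_j \in V_{S_j}$ and $x_j \in V_{J_j}$,
\begin{equation} \label{eq:two}
t(\alpha_1 \otimes \alpha_2 \otimes x_1 \otimes x_2)=\sum_{c=1}^r t(\alpha_1 \otimes z_c \otimes \hat{x}_1)\, t(y_c \otimes \alpha_2 \otimes \hat{x}_2).
\end{equation}
Let $A(x)$ be the $r \times r$ matrix with entries $t(y_a \otimes z_b \otimes \hat{x})$. By \eqref{eq:two}, we have $A(x_1 \otimes x_2)=A(x_1)A(x_2)$ whenever $x_1$ and $x_2$ involve disjoint sets of factors. In particular, $A(V_i)$ and $A(V_j)$ commute for $i \ne j$. Using \eqref{eq:two} with $J_1=\emptyset$ and then with $J_2=\emptyset$, we also see that $(\alpha_1 \otimes \alpha_2)t$ is a linear combination of the entries of $A$.

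Choose $S_3 \subset I'$, of size at most $r^2$, so that the $A(V_i)$ with $i \in S_3$ span the same space as all the $A(V_i)$. Put $I''=I' \setminus S_3$. For $i \in I''$, the space $A(V_i)$ commutes with this entire span. So the matrices in $\bigcup_{i \in I''} A(V_i)$ commute with one another, and are upper triangular in a suitable basis. The $a$th diagonal entry is a linear form on $V_i$, which is non-zero because $A(u_i)$ is the identity. It thus defines a word $\lambda^a$ on $I''$.

If $T_1, \ldots, T_r$ are upper triangular and the $a$th diagonal entry of $T_a$ is zero, then $T_1 \cdots T_r=0$. Therefore $A(x)=0$ for every $(\lambda^1, \ldots, \lambda^r)$-zero $x \in V_{I''}$. It follows that this list kills $\alpha t$ for every pure $\alpha \in V_{I \setminus I''}$, and $t$ is tame by \eqref{eq:pin}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tame}]
We use induction on $d$. Let $d \ge 3$ and let $t$ be $d$-bounded.

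\textit{Step 1: an expansion valid for all flattenings.} By Lemma~\ref{lem:identity}, we can apply Lemma~\ref{lem:expand} to the family of $d$-flattenings of $t$. This gives a flattening $(I_1, \ldots, I_d)$ and anchors in the spaces $V_{I_j}$. For each $j$ in turn, apply Lemma~\ref{lem:contract} to the map on $V_{I_j}$ that records the values of $t$ against all tuples of anchors in the other slots. Without changing the values of $t$ on tuples of anchors, we can thereby replace the anchors by vectors $y_{j,l} \otimes u_{I_j \setminus S_j}$. Here $S_j \subset I_j$ is finite, $y_{j,l} \in V_{S_j}$, and $u$ is a pure tensor on $I'=I \setminus S$, where $S=\bigcup_j S_j$.

By Lemma~\ref{lem:common} and \eqref{eq:pin}, it suffices to show that $g=(\alpha_1 \otimes \cdots \otimes \alpha_d)t$ is tame for any given $\alpha_j \in V_{S_j}$. Let $\cG$ be the finite set of forms $(\beta_1 \otimes \cdots \otimes \beta_d)t$ in which each $\beta_j$ is either $\alpha_j$ or some $y_{j,l}$, and put $m=|\cG|$. For any decomposition $I'=J_1 \sqcup \cdots \sqcup J_d$, Lemma~\ref{lem:expand} applies to the flattening with parts $S_j \cup J_j$ and the vectors $y'_{j,l}=y_{j,l} \otimes u_{J_j}$. Thus, for $x_j \in V_{J_j}$, we have
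\begin{equation} \label{eq:rule}
g(x_1 \otimes \cdots \otimes x_d)=\sum_{\nu} c_{\nu} \prod_{B \in \rho_{\nu}} g_{\nu,B}(\hat{x}_B), \qquad x_B=\bigotimes_{j \in B} x_j.
\end{equation}
Here $g_{\nu,B} \in \cG$, each $\rho_{\nu}$ has at least two blocks, and the number of terms is finite and independent of the decomposition.

\textit{Step 2: contracting against null vectors.} Let $T \subset I'$ have at most $m+1$ elements. Call $x \in V_T$ \defn{null} if $h(\hat{x})=0$ for all $h \in \cG$. The null vectors form a subspace of $V_T$ of codimension at most $m$. Let $x$ be null, and take $J_1=T$ and $x_1=x$ in \eqref{eq:rule}. A term vanishes if $\{1\}$ is a block of $\rho_{\nu}$. In every other term, $\rho_{\nu}$ divides $\{2, \ldots, d\}$ into at least two blocks. Thus $xg$ is $(d-1)$-bounded, and so it is tame by induction. The null vectors, for all $T$ as above, form an internal set. By Lemma~\ref{lem:common} applied to $g$, there is one list $\Lambda$ that kills $xg$ for all null $x$.

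\textit{Step 3: contracting against $\Lambda$-zeros.} Let $z$ be a $\Lambda$-zero whose support $Z \subset I'$ has size equal to the length of $\Lambda$. If $T \subset I' \setminus Z$ has at most $m+1$ elements and $x \in V_T$ is null, then $x(zg)=z(xg)=0$. So the $2$-flattening of $zg$ along $T$ and its complement has rank at most $m$.

It follows that every $2$-flattening $(J,J')$ of $zg$ has rank at most $m$. Otherwise, evaluation against $m+1$ suitable vectors of $V_{J'}$ would give a surjection $V_J \to \Omega^{m+1}$. Lemma~\ref{lem:contract} would then produce $T \subset J$, with $|T| \le m+1$, along which the flattening has rank greater than $m$.

By Lemma~\ref{lem:two}, each $zg$ is tame. By Lemma~\ref{lem:common}, one list $\Lambda'$ kills all of them. The concatenation of $\Lambda$ and $\Lambda'$ therefore kills $g$, and $g$ is tame by Lemma~\ref{lem:tame}.
\end{proof}

\subsection{Descent} \label{ss:descent}

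We now return to ordinary tensors. The proof of the minor theorem requires the following more precise version of Theorem~\ref{thm:struc}.

\begin{proposition} \label{prop:descent}
Let $s$ be a tensor over $k$ of positive order, and let $t_1, t_2, \ldots$ be non-zero tensors over $k$, none of which has $s$ as a minor. After passing to a subsequence, there exist integers $R$ and $D$, a finite extension $\ell/k$, an action of $\Gal(\ell/k)$ on $[R]$, and, for each $n$, words $\lambda_n^1, \ldots, \lambda_n^R$ and tensors $t_n^1, \ldots, t_n^R$ over $\ell$, such that:
\begin{enumerate}[(a)]
\item $t_n=\sum_a t_n^a$, and $t_n^a$ has degree at most $D$ at $\lambda_n^a$;
\item $\sigma \lambda_n^a=\lambda_n^{\sigma a}$ and $\sigma t_n^a=t_n^{\sigma a}$ for all $\sigma \in \Gal(\ell/k)$;
\item for $a \ne b$, the number of places where $\lambda_n^a$ and $\lambda_n^b$ differ tends to infinity with $n$.
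\end{enumerate}
\end{proposition}

\begin{proof}
Adding a one-dimensional factor to $s$, we may assume that it has order $d \ge 2$. By Corollary~\ref{cor:universal}, the ultraproduct $t$ of the $t_n$ is $d$-bounded. It is therefore tame.

The $q$-power Frobenius $\sigma$ acts on internal words and forms. It fixes $t$, so it permutes the spectrum of $t$ and the corresponding parts. Consider an orbit of size $b$ in the spectrum, and a word $\lambda$ in one of its classes. The words $\sigma^b\lambda$ and $\lambda$ differ at finitely many places. Replacing $\lambda_i$ by a $k$-rational line at each of these places, we get $\sigma^b \lambda=\lambda$. Use the words $\sigma^j\lambda$ to represent the classes in this orbit.

We obtain $t=\sum_{a=1}^R t^a$ with $t^a \in E^D_{\lambda^a}(I)$, where $\sigma$ permutes the pairs $(\lambda^a,t^a)$. Let $\ell$ be the extension of $k$ whose degree is the order of this permutation. By \L o\'s's theorem, for a set of $n$ belonging to the ultrafilter, the $n$th terms of these words and tensors are defined over $\ell$ and satisfy (a) and (b). For each $N$, the set of $n$ for which the words pairwise differ in more than $N$ places also belongs to the ultrafilter. We can thus choose a subsequence satisfying (c) as well.
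\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:struc}]
If the theorem fails for $s$, choose for each $n$ a tensor $t_n$ that violates it with $c=n$. These tensors are non-zero, and Proposition~\ref{prop:descent} gives a contradiction.
\end{proof}

\section{Forms on colored spaces} \label{s:colored}

The subject of this section is forms of bounded degree, under substitutions with disjoint supports. We show that they are well-quasi-ordered (Theorem~\ref{thm:colored}). All vector spaces are finite dimensional over $k$.

\subsection{Definitions}

Fix a finite set $P$, whose elements we call \defn{pinned colors}. A \defn{colored space} is a vector space $U=\bigoplus_{i \in P \sqcup I} U_i$, where $I$ is a finite set of \defn{free colors}. For $J \subset I$, put $U(J)=\bigoplus_{i \in J} U_i$. A \defn{morphism} $\psi \colon U' \to U$ of colored spaces is a linear map such that $\psi(U'_p) \subset U_p$ for $p \in P$, and $\psi(U'_j) \subset U(J_j)$ for pairwise disjoint sets $J_j \subset I$ indexed by the free colors $j$ of $U'$. The \defn{support} of $\psi$ is the union of the smallest possible sets $J_j$.

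Let $A \subset P$ and $f \ge 0$. A \defn{form of type $(A,f)$} on $U$ is a collection $F$ of multilinear forms on
\begin{displaymath}
\prod_{p \in A} U_p \times U_{i_1} \times \cdots \times U_{i_f},
\end{displaymath}
one for each $f$-tuple $(i_1, \ldots, i_f)$ of \emph{distinct} free colors. Its \defn{degree} is $|A|+f$, and the last $f$ slots are its \defn{free slots}. If $J_1, \ldots, J_f \subset I$ are pairwise disjoint then $F$ defines a multilinear form $F[J_1, \ldots, J_f]$ on $\prod_{p \in A} U_p \times \prod_a U(J_a)$, which we call a \defn{cut} of $F$. In particular, $F$ has a pullback $\psi^*F$ along any morphism $\psi$.

A \defn{signature} is a finite list of types. A \defn{system} of a given signature is a colored space with a list of forms of these types. A morphism of systems is a morphism of colored spaces that pulls each form back to the corresponding form.

\begin{theorem} \label{thm:colored}
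Fix $P$ and a signature. For any sequence of systems $U^1, U^2, \ldots$ there exist $m<n$ and a morphism of systems $U^m \to U^n$.
\end{theorem}

By Ramsey's theorem, the conclusion implies that there is a subsequence in which the first system has a morphism to every later one. We will use it in this form.

\subsection{Two lemmas}

A form is a \defn{product} if its slots can be divided into two non-empty groups so that it equals $G \cdot H$, where $G$ and $H$ are forms in the two groups of slots. Pullback is compatible with products. The \defn{complexity} $\cx(F)$ is the least $c$ such that, after deleting at most $c$ free colors, $F$ is a sum of at most $c$ products; it is $\infty$ if there is no such $c$. Complexity is subadditive, and is not increased by scalar multiplication. Deleting $c$ free colors lowers it by at most $c$.

\begin{lemma} \label{lem:cut}
Given $e \ge 1$ and $\epsilon>0$, there is a constant $c$ such that every form $F$ of degree $e$ with $\cx(F)>c$ has a cut $F[J_1, \ldots, J_f]$ of bias less than $\epsilon$, with $|J_a| \le c$ for all $a$.
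\end{lemma}

\begin{proof}
A non-zero linear form has bias zero, so we can take $c=1$ if $e=1$. Let $e \ge 2$. By Theorem~\ref{thm:known}(b) and Lemma~\ref{lem:identity}, the $e$-linear forms of bias at least $\epsilon$ satisfy a common identity, of degree $N$ say. Suppose that every cut of $F$ with all $|J_a| \le N$ has bias at least $\epsilon$. We show that $\cx(F) \le c$, where $c=\max(eN,(N!)^{e-1})$.

Every cut of $F$ satisfies the identity, since by multilinearity it is enough to check this on vectors that each have a single color. Apply Lemma~\ref{lem:expand} to the family of all cuts, taking each anchor to have a single color. Let $C_a$ be the set of colors of the anchors in the $a$th free slot. These sets are pairwise disjoint, and their union $C$ has at most $eN$ elements. If $i_1, \ldots, i_f$ are distinct free colors outside $C$, then \eqref{eq:expand} holds for the cut with $J_a=C_a \cup \{i_a\}$, with the same anchors and coefficients. So after deleting $C$, the form $F$ is a sum of at most $(N!)^{e-1}$ products.
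\end{proof}

\begin{lemma} \label{lem:support}
For each system $U'$ there is a constant $c$ such that, if there is a morphism of systems $U' \to U$, then there is one whose support has at most $c$ elements.
\end{lemma}

\begin{proof}
Let $\psi$ be a morphism. For $\delta \in \{0,1\}^I$, let $\psi_{\delta}$ be $\psi$ followed by the projection that kills $U_i$ whenever $\delta_i=0$. The condition that $\psi_{\delta}$ be a morphism of systems is given by polynomial equations $h_1(\delta)=\cdots=h_b(\delta)=0$, whose number and degrees are bounded in terms of $U'$. The polynomial $\prod_j (1-h_j^{q-1})$ is non-zero exactly at the solutions, and $\delta=(1, \ldots, 1)$ is a solution. Reduce this polynomial modulo the relations $\delta_i^2=\delta_i$, and choose a monomial of least degree in the result. The indicator vector of this monomial is a solution with boundedly many non-zero entries.
\end{proof}

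\subsection{Proof of Theorem~\ref{thm:colored}}

To a type $(A,f)$ attach the pair $(|A|+f,f)$, and order these pairs lexicographically. We argue by induction on the largest pair $(e,f)$ in the signature, for all $P$ simultaneously. If the signature is empty or $e=0$ then all forms are scalars. Two of the systems then have the same scalars, and $\psi=0$ is a morphism between them. So assume $e \ge 1$. Call a form in the signature \defn{top} if its pair is $(e,f)$, and \defn{lower} otherwise.

\textit{Step 1: regularization.} For $A \subset P$ with $|A|=e-f$, let $M_A$ be the free $k[\fS_f]$-module on the top forms of type $(A,f)$. Each $m \in M_A$ defines a form $F^n(m)$ on $U^n$, with the symmetric group permuting the free slots. The sets $M_A$ are finite. So, passing to a subsequence, we may assume that for each $m$ the sequence $\cx(F^n(m))$ is either bounded or tends to infinity. The $m$ of the first kind form a subspace $N_A \subset M_A$.

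We claim that we may also assume the following:
\begin{itemize}
\item[$(\ast)$] For $m \in N_A$, the form $F^n(m)$ is a sum of products of lower forms, by a formula that is independent of $n$.
\end{itemize}
Indeed, there are sets $C^n$ of free colors, of bounded size, outside of which all these forms are sums of boundedly many products. Passing to a subsequence, we may assume that $|C^n|$, the number of products, and the division of the slots in each product are independent of $n$. Identify the $C^n$ with a fixed set $C$, and declare these colors to be pinned.

Each form now breaks into pieces, according to which of its free slots have which colors in $C$. One piece is its restriction to the remaining free colors. The other pieces have the same degree and fewer free slots. Replace every form by its pieces, and add the factors of the above products to the signature. A morphism between the new systems is a morphism between the old ones. The new top forms are the restrictions of the old ones, so the spaces $M_A$ and $N_A$ are unchanged. This achieves $(\ast)$.

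\textit{Step 2: matching the lower forms.} Apply the inductive hypothesis to the lower forms. After passing to a subsequence, we have morphisms of colored spaces $\psi^n \colon U^1 \to U^n$ that respect all lower forms. By Lemma~\ref{lem:support}, we may take their supports to have bounded size.

Let $\epsilon>0$ be a constant depending only on $U^1$ and the signature, to be specified in Step~3. We claim that, for large $n$, there are pairwise disjoint sets $J_j$ of free colors of $U^n$, indexed by the free colors $j$ of $U^1$ and disjoint from the support of $\psi^n$, such that
\begin{equation} \label{eq:bias}
\bias\big( F^n(m)[J_{j_1}, \ldots, J_{j_f}] \big)<\epsilon
\end{equation}
for all $A$, all $m \in M_A \setminus N_A$, and all distinct $j_1, \ldots, j_f$. To see this, start with empty sets and treat these finitely many requirements one at a time. At each stage, delete the support of $\psi^n$ and the colors used so far. Only boundedly many colors are deleted, so for large $n$ the complexity of $F^n(m)$ is still large enough for Lemma~\ref{lem:cut}. Add the sets provided by that lemma to $J_{j_1}, \ldots, J_{j_f}$. By Theorem~\ref{thm:known}(c), enlarging the sets preserves the requirements already met. This proves the claim. Fix such an $n>1$.

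\textit{Step 3: correcting the top forms.} Choose a basis of each $U^1_i$, and order the free colors of $U^1$. For each basis vector $w$ introduce an unknown vector $y_w$. It ranges over $U^n_p$ if $w$ has the pinned color $p$, and over $U^n(J_j)$ if $w$ has the free color $j$. For any values of the unknowns, $\psi(w)=\psi^n(w)+y_w$ defines a morphism of colored spaces. Consider the following equations, in which $\mathbf{w}$ is a tuple of basis vectors with distinct colors, of the appropriate type:
\begin{itemize}
\item[(L)] $G^n(\psi\mathbf{w})-G^1(\mathbf{w})=0$, for each lower form $G$ and each $\mathbf{w}$;
\item[(T)] $F^n(m)(\psi\mathbf{w})-F^1(m)(\mathbf{w})=0$, for each $A$, each $m$ in a fixed basis of a complement of $N_A$ in $M_A$, and each $\mathbf{w}$ whose free colors are increasing.
\end{itemize}
Let $a$ and $b$ be the numbers of equations in (L) and (T). They do not depend on $n$, and we take $\epsilon=q^{-ea-b}$.

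The equations are multi-affine of degree at most $e$ in the unknowns, and those in (L) hold at $y=0$. Consider a linear combination in which some equation of (T), with tuple $\mathbf{w}$, has non-zero coefficient. The set of $e$ unknowns attached to $\mathbf{w}$ determines both $A$ and $\mathbf{w}$. No equation in (L) involves all of these unknowns, since a lower form has degree less than $e$ or has fewer than $f$ free slots. The component of the combination in these unknowns is therefore a cut $F^n(m)[J_{j_1}, \ldots, J_{j_f}]$ with $m \notin N_A$. By \eqref{eq:bias} and Proposition~\ref{prop:solve}, the equations have a solution.

The resulting $\psi$ respects the lower forms. By $(\ast)$, we have $\psi^*F^n(m)=F^1(m)$ for $m \in N_A$. Together with (T), this gives the same equality for all $m \in M_A$ on tuples with increasing free colors. Since $M_A$ is stable under $\fS_f$, it holds on all tuples. Thus $\psi$ is a morphism of systems. \qed

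\section{The minor theorem} \label{s:minor}

We now combine Proposition~\ref{prop:descent} and Theorem~\ref{thm:colored} to prove the main theorem. We then show that it fails if factors cannot be grouped.

\subsection{Proof of Theorem~\ref{thm:minor}}

Suppose first that infinitely many of the $t_n$ have the same order $d$. The result then follows from Theorem~\ref{thm:colored} with $P=[d]$, no free colors, and one form of type $(P,0)$. We may thus assume that the orders tend to infinity. A zero tensor is a minor of every tensor of larger order, so we may assume that all $t_n$ are non-zero. We may also assume that $t_1$ is not a minor of any later term. Apply Proposition~\ref{prop:descent} to $t_2, t_3, \ldots$, and renumber the resulting subsequence as $t_1, t_2, \ldots$. Write $I(n)$ for the index set of $t_n$ and $V^n_i$ for its factors. Put $\Gamma=\Gal(\ell/k)$.

\textit{Step 1: from tensors to systems.} Choose a representative $a$ of each $\Gamma$-orbit in $[R]$, and let $\ell_a$ be the fixed field of its stabilizer. Then $\lambda_n^a$ and $t_n^a$ are defined over $\ell_a$. Let $U^n_i$ be a $k$-vector space of dimension $\dim V^n_i-1$. For each representative $a$, choose an $\ell_a$-linear isomorphism
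\begin{displaymath}
\ell_a \otimes_k (V^n_i)^* \cong \{ \text{$k$-affine functions $U^n_i \to \ell_a$} \}
\end{displaymath}
that takes the $i$th line of $\lambda^a_n$ to the constant functions. Taking tensor products, we identify tensors over $\ell_a$ with $\ell_a$-valued multi-affine functions, and degree at $\lambda_n^a$ with degree. In particular,
\begin{displaymath}
t_n^a=\sum_{S \subset I(n),\ |S| \le D} t^a_{n,S},
\end{displaymath}
where $t^a_{n,S}$ is a $k$-multilinear map from $\prod_{i \in S} U^n_i$ to $\ell_a$.

Regard $U^n=\bigoplus_i U^n_i$ as a colored space with no pinned colors. For each representative $a$ and each $0 \le f \le D$, the maps $t^a_{n,S}$ with $|S|=f$ make up an $\ell_a$-valued form of type $(\emptyset,f)$. Taking coordinates in a $k$-basis of $\ell_a$, we turn $U^n$ into a system whose signature does not depend on $n$. By Theorem~\ref{thm:colored} and Lemma~\ref{lem:support}, after passing to a subsequence there are morphisms of systems $U^1 \to U^n$ with supports of bounded size.

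\textit{Step 2: grouping the factors.} Take $n$ large and let $\psi \colon U^1 \to U^n$ be such a morphism. We have $|I(n)| \to \infty$, and Proposition~\ref{prop:descent}(c) holds. We can therefore distribute the colors outside the support of $\psi$ so as to obtain a decomposition $I(n)=\bigsqcup_{j \in I(1)} I_j$ with the following properties: each $I_j$ is non-empty, $\psi(U^1_j) \subset U^n(I_j)$, and $I_j$ separates $\lambda^1_n, \ldots, \lambda^R_n$ to order $D+1$. Put $E^a_j=E^D_{\lambda^a_n}(I_j)$. By \eqref{eq:E}, we have $t_n^a \in \bigotimes_j E^a_j$.

Let $a$ be a representative, and work over $\ell_a$. An element $h \in E^a_j$ is a multi-affine function on $U^n(I_j)$. Let $h_{\le 1}$ be the sum of its components of degree at most one. Define
\begin{displaymath}
\theta^a_j \colon E^a_j \to \ell_a \otimes_k (V^1_j)^*, \qquad h \mapsto h_{\le 1} \circ \psi|_{U^1_j}.
\end{displaymath}
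The map $\bigotimes_j \theta^a_j$ kills $t^a_{n,S}$ if $S$ meets some $I_j$ twice, and otherwise takes it to $t^a_{n,S} \circ \psi$. Fix $T \subset I(1)$, and sum over the sets $S$ that have one element in $I_j$ for each $j \in T$ and no other elements. As $\psi$ is a morphism of systems, the sum is $t^a_{1,T}$ (both are zero if $|T|>D$). Therefore
\begin{equation} \label{eq:theta}
\Big( \bigotimes_j \theta^a_j \Big)(t^a_n)=t^a_1.
\end{equation}

\textit{Step 3: descent to $k$.} Extend scalars to $\ell$, and put $\theta_j^{\sigma a}=\sigma \theta^a_j \sigma^{-1}$ for $\sigma \in \Gamma$. This is well-defined because $\theta^a_j$ is defined over $\ell_a$. By Proposition~\ref{prop:descent}(b), equation \eqref{eq:theta} now holds for all $a \in [R]$.

By Lemma~\ref{lem:sep}(a), the sum $\sum_a E^a_j$ inside $\ell \otimes_k (V^n_{I_j})^*$ is direct. This subspace is $\Gamma$-stable, and the maps $\theta^a_j$ assemble into a $\Gamma$-equivariant linear map from it to $\ell \otimes_k (V^1_j)^*$. By Galois descent, this map comes from a $k$-linear map defined on a subspace of $(V^n_{I_j})^*$. Extend the latter to a $k$-linear map $\theta_j \colon (V^n_{I_j})^* \to (V^1_j)^*$. Summing \eqref{eq:theta} over $a$ gives $(\bigotimes_j \theta_j)(t_n)=t_1$. The duals $V^1_j \to V^n_{I_j}$ of the $\theta_j$ thus exhibit $t_1$ as a minor of $t_n$. \qed

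\subsection{An antichain}

Say that $s$ is a \defn{simple minor} of $t$ if it is obtained by contracting some factors of $t$ against vectors, applying linear maps to the remaining factors, and reordering. This is not a well-quasi-order, even when all factors have dimension two.

\begin{example} \label{ex:cycles}
Identify tensors on $(k^2)^{\otimes n}$ with multi-affine polynomials in $x_1, \ldots, x_n$, and let $\lambda$ be the word given by the constant functions. For $n \ge 7$, put $c_n=\sum_{i \in \mathbf{Z}/n} x_ix_{i+1}$. We claim that $c_n$ is not a simple minor of $c_m$ for any $m>n$.

Up to a scalar, contracting the $i$th factor either substitutes a constant for $x_i$ or differentiates with respect to $x_i$. Contracting $m-n$ factors of $c_m$ thus gives a polynomial $g$ of degree at most two whose quadratic monomials form a forest. Suppose that $c_n$ is a pullback of $g$ along linear maps on the factors. These maps are invertible, since the flattening of $c_n$ along any one factor has rank two. So $c_n$ has degree at most two at the pullback $\mu$ of $\lambda$.

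Let $D_i$ be contraction against a non-zero vector annihilated by $\mu_i$. It is a derivative if $\mu_i=\lambda_i$ and a substitution otherwise, and any three of the $D_i$ together annihilate $c_n$. Suppose some $D_i$ is a substitution. Two adjacent derivatives turn $c_n$ into a non-zero constant, which survives a substitution, so no two of the derivatives are adjacent. There are then at least three substitutions. But three substitutions remove at most six of the $n$ quadratic monomials, a contradiction. Hence $\mu=\lambda$. The linear maps are then affine changes of the individual variables, and these preserve the graph of quadratic monomials. This is impossible, as the graph of $c_n$ is a cycle.
\end{example}

\end{document}
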